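\documentclass[12pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\Ds}{(-\Delta)^s}
\newcommand{\wt}{\widetilde}
\newcommand{\bU}{\mathbf U}
\newcommand{\bV}{\mathbf V}
\newcommand{\bW}{\mathbf W}
\newcommand{\bH}{\mathbf H}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bPhi}{\mathbf\Phi}
\newcommand{\bPsi}{\mathbf\Psi}
\newcommand{\UU}{\mathcal U}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\case}[1]{\medskip\noindent\underline{{\em #1}\,:}\ }

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
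\newtheorem{openproblem}[theorem]{Open problem}
\numberwithin{equation}{section}

\begin{document}

\title[Bounded traveling waves of the fractional KdV equation]
{Bounded traveling waves of the fractional KdV equation: symmetry, periodicity, and classification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify all bounded solutions of $\Ds u=-u+u^2$ in $\R$ for every $1/2<s<1$. Up to translations, they are the two constants, the ground state, and a one-parameter family of periodic functions which are even and decreasing in half a period. No periodicity, symmetry, decay, or minimality is assumed. In particular, a bounded solution is determined by its value and its derivative at one point.

This extends the 1991 theorem of Amick and Toland on the integrable case $s=1/2$ to every order between the Benjamin-Ono and the Korteweg-de Vries equations. For these orders and all quadratic nonlinearities, it answers a question of Sol\`a-Morales and an open problem of Cabr\'e, Csat\'o, and Mas. The proof rests on a maximum principle for the conjugate of the Caffarelli-Silvestre extension, evaluated at its points of contact with a family of rescaled periodic waves.
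\end{abstract}

\maketitle

\section{Introduction}

\subsection{A classification result for bounded solutions}

The bounded solutions of $-u''=f(u)$ in $\R$ can be read off from the phase plane. Each one is monotone, or a single symmetric bump, or periodic. In the last case it is even about its extrema and monotone between them. All this comes from the fact that a solution is determined by the values of $u$ and $u'$ at one point.

Sol\`a-Morales asked whether the same list is complete for
\begin{equation}\label{eq:general}
\Ds u=f(u)\quad\text{in }\R,
\end{equation}
where $\Ds$ is the operator with symbol $|\xi|^{2s}$. The question is recorded by Cabr\'e, Csat\'o, and Mas \cite{CCM}, and again in the survey \cite{Cabre}. The two cases in which these references report an answer have $s=1/2$ and are completely integrable. One is the Benjamin-Ono nonlinearity $f(u)=-u+u^2$, solved by Amick and Toland \cite{AT}. The other is the Peierls-Nabarro nonlinearity, which Toland \cite{Toland} reduced to the first. For general $s$ and $f$, it is proved in \cite{CCM} that periodic constrained minimizers are even and monotone in half a period. Whether this holds for every periodic solution is \cite[Open problem 1.2]{CCM}.

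This paper concerns the equation of Amick and Toland outside the integrable case:
\begin{equation}\label{eq:main}
\Ds u=-u+u^2\quad\text{in }\R.
\end{equation}
Its finite energy solutions are understood. Frank and Lenzmann \cite{FL} proved uniqueness of the ground state. Every positive solution in $H^s(\R)$ is symmetric and strictly decreasing about some point \cite[Proposition 3.1]{FLS}, and Fall and Weth \cite[Theorem 1.3]{FW} showed that for $1/6<s<1$ there is exactly one even positive solution in $H^s(\R)$. We denote it by $Q$. For $s>1/2$, another proof of its uniqueness is contained in the work of Jiang, Zeng, and Zhou \cite{JZZ}. Symmetric periodic solutions have been constructed in \cite{BGQ,CB,NLP}, among others. None of these works excludes periodic solutions with several crests per period, asymmetric ones, or bounded solutions that oscillate without being periodic. Such solutions are not unnatural: in the water wave problem, waves with several crests per period do exist \cite{BDT}.

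The closest recent result is on a different equation. Jin, Liao, and Xiong \cite{JLX} classified the singular solutions of the boundary Yamabe equation and, in a follow-up work announced there, those of the fractional Yamabe equation; orders close to $1$ had been treated in \cite{ADORW}. Their method uses a spectral gap on the compact cross-section of the extended problem. For \eqref{eq:main} the cross-section is a half-line and there is no such gap.

Our main result is the following. Here and below, a solution is a bounded distributional solution.

\begin{theorem}\label{thm:main}
Let $1/2<s<1$. Then:
\begin{itemize}
\item[$(a)$] For each $M\in(1,Q(0))$ there are $L_M>0$ and an even $2L_M$-periodic solution $v_M$ of \eqref{eq:main} with $v_M(0)=M$ and $v_M'<0$ in $(0,L_M)$. Both depend smoothly on $M$. Moreover, $v_M\to1$ as $M\downarrow1$, and $v_M\to Q$ locally uniformly as $M\uparrow Q(0)$.
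\item[$(b)$] Every bounded solution of \eqref{eq:main} is, up to a translation, one of the functions $0$, $1$, $Q$, or $v_M$.
\item[$(c)$] Two bounded solutions of \eqref{eq:main} with the same value and the same derivative at one point coincide in $\R$.
\end{itemize}
\end{theorem}

\subsection{Quadratic nonlinearities and dispersive equations}

A traveling wave $w(x,t)=u(x-ct)$ of the fractional KdV equation
\[
w_t-\Ds w_x+(w^2)_x=0
\]
solves \eqref{eq:general} with $f(u)=u^2-cu+A$, where $A$ is a constant of integration. The values $s=1/2$ and $s=1$ give the Benjamin-Ono and the KdV equations. The next statement therefore covers all bounded traveling waves, of any speed, for all intermediate dispersions.

\begin{corollary}\label{cor:quadratic}
Let $1/2<s<1$ and let $f$ be any real polynomial of degree two. Then, after a translation, every nonconstant bounded solution of \eqref{eq:general} is even, and it is either strictly monotone in $(0,+\infty)$, or periodic and strictly monotone in half its period.
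\end{corollary}

The questions of \cite{CCM} for general $f$ are not settled here. We use $s>1/2$ for the decay of the conjugate function introduced below and for the superadditivity of $|\xi|^{2s}$. The exact form of the nonlinearity is essential in Lemma \ref{lem:height} and Proposition \ref{prop:barrier}.

\begin{openproblem}
Does Theorem \ref{thm:main} hold for $1/6<s<1/2$? Does it hold for $s>1/2$ when $u^2$ is replaced by $|u|^p$, with $p>1$?
\end{openproblem}

\subsection{The method of contacts}

Let $U$ be the Caffarelli-Silvestre extension of a solution. It has a conjugate function $\wt U$, which for $s>1/2$ is bounded and tends to zero far from the boundary. We compare $U$ with functions $\Psi$ obtained from the periodic waves by translation and affine rescaling. At each point where $U$ and $\Psi$ agree to first order we consider the number $\wt U-\wt\Psi$. We show by a degree argument that its absolute value cannot have a positive maximum, neither in the interior nor on the boundary. Hence it vanishes, and this forces $U$ to be one of the waves.

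On the boundary, the argument needs the closed curves $(v_M,\wt v_M)$ to be nested, where $\wt v_M$ is the trace of the conjugate function. We prove this by continuation in $M$. The main input is a bound for the height of the waves, obtained on the Fourier side, which is an equality for the Benjamin-Ono equation.

The use of a conjugate function together with a maximum principle goes back to \cite{AT}, where for $s=1/2$ it leads to an explicit complex ODE. A Fourier side proof of uniqueness for the Benjamin-Ono solitary wave is due to Albert \cite{Albert}. Comparing a solution with a family of model solutions through the index of their contacts is an idea of H.~Hopf \cite{Hopf}; see Mira \cite{Mira} for a version in planar elliptic problems.

\subsection*{Plan of the paper}
\begin{itemize}
\item In Section \ref{sec:pairs} we introduce the conjugate extension and prove that contacts persist under perturbation.
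\item In Section \ref{sec:waves} we obtain estimates for symmetric periodic waves.
\item In Section \ref{sec:family} we construct the family $v_M$ and show that it is nested.
\item In Section \ref{sec:barrier} we prove that a solution with positive infimum avoids the orbit of a large wave.
\item In Section \ref{sec:contact} we classify the solutions with positive infimum.
\item In Section \ref{sec:proofs} we treat the solutions with zero infimum and prove Theorem \ref{thm:main} and Corollary \ref{cor:quadratic}.
\end{itemize}

\section{The conjugate extension and its zeros}\label{sec:pairs}

From now on $1/2<s<1$, and
\[
a:=1-2s\in(-1,0),\qquad f(r):=r^2-r,\qquad F(r):=r^3/3-r^2/2 .
\]
We write $\HH=\R\times(0,+\infty)$ and identify $z=(x,y)$ with $x+iy$.

Rotating the contour in the Fourier integral, the kernel of $(\Ds+1)^{-1}$ is
\[
G(x)=\frac1\pi\int_0^{\infty}\frac{r^{2s}\sin(\pi s)}{|1+r^{2s}e^{i\pi s}|^2}\,e^{-r|x|}\,dr .
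\]
Thus $G$ is bounded, even, decreasing in $|x|$, and has integral $1$. It is comparable to $(1+|x|)^{-1-2s}$, and $|G'(x)|\geq C^{-1}(1+|x|)^{-2-2s}$ for $x\ne0$. Equation \eqref{eq:main} is equivalent to $u=G*u^2$, so every solution other than $0$ is positive. Since $G'\in L^1(\R)$, Leibniz's rule and induction give
\begin{equation}\label{eq:analytic}
\|u^{(n)}\|_\infty\leq n!\,\|G'\|_{L^1}^n\|u\|_\infty^{n+1}.
\end{equation}
In particular, solutions are real analytic.

Let $u$ be any function with bounded derivatives of all orders, and let $U$ be its bounded Caffarelli-Silvestre extension \cite{CS}. For $\sigma(y)=d_sy^a$, with a suitable constant $d_s>0$,
\[
\operatorname{div}(\sigma\nabla U)=0\ \text{ in }\HH,\qquad U(\cdot,0)=u,\qquad -\lim_{y\downarrow0}\sigma U_y=\Ds u .
\]
By the Poisson formula, each $\partial_x^jU$ is bounded and $|\nabla\partial_x^jU|\leq C_j/y$. As $-1<a<0$, we can define
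\begin{equation}\label{eq:conj}
\wt U(x,y):=-\int_y^{\infty}\sigma(y')\,U_x(x,y')\,dy',\qquad\text{and then}\qquad|\wt U|\leq C(1+y)^a .
\end{equation}

\begin{definition}
A {\em pair} is a function $\bW=W+i\wt W$ which is smooth in $\HH$, is continuous in $\overline\HH$ together with all its $x$-derivatives, and solves
\begin{equation}\label{eq:CR}
\wt W_x=-\sigma W_y,\qquad\wt W_y=\sigma W_x\qquad\text{in }\HH .
\end{equation}
We denote the traces of $W$ and $\wt W$ on $\{y=0\}$ by $w$ and $\wt w$.
\end{definition}

The function $\bU=U+i\wt U$ is a pair, which we call {\em the pair of $u$}. If $u$ solves \eqref{eq:main}, then $\wt u'=f(u)$. Pairs form a real vector space that contains the complex constants and is closed under $\partial_x$. They are real analytic in $\HH$. If $\bW$ is a pair and $r>0$, so is $W(rz)+ir^{-a}\wt W(rz)$.

Suppose that a pair $\bW\not\equiv0$ vanishes at $z_0=(x_0,y_0)\in\HH$. By \eqref{eq:CR}, its Taylor series starts as
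\begin{equation}\label{eq:interior}
W+i\wt W/\sigma(y_0)=\gamma(z-z_0)^n+O(|z-z_0|^{n+1}),\qquad\gamma\neq0,\quad n\geq1 .
\end{equation}
Hence interior zeros are isolated and have positive index, and nonconstant pairs are open maps in $\HH$. Also, near $z_0$ the set $\{W=0\}$ consists of $2n$ arcs leaving $z_0$, along which $\wt W$ is alternately increasing and decreasing.

At the boundary, the role of $z^n$ is played by other pairs. Iterating the identities $W=w-\int_0^y\wt W_x/\sigma$ and $\wt W=\wt w+\int_0^y\sigma W_x$, we get for every $p\ge1$, locally uniformly in $x$,
\begin{equation}\label{eq:expansion}
\begin{split}
W&=\sum_{0\le j<p}\big(A_jy^{2j}w^{(2j)}+A_j'y^{2j+1-a}\wt w^{(2j+1)}\big)+O(y^{2p}),\\
\wt W&=\sum_{0\le j<p}\big(B_jy^{2j}\wt w^{(2j)}+B_j'y^{2j+1+a}w^{(2j+1)}\big)+O(y^{2p}),
\end{split}
\end{equation}
with coefficients depending only on $s$. For $w=x^n$ and $\wt w=0$ the sums terminate and define a pair $\bH_n$. Its components are homogeneous of degrees $n$ and $n+a$. Moreover, $\partial_x\bH_n=n\bH_{n-1}$ and $\wt H_1=\int_0^y\sigma$.

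\begin{lemma}\label{lem:boundary}
Let $n\geq1$.
\begin{itemize}
\item[$(i)$] The function $\theta\in[0,\pi]\mapsto\bH_n(e^{i\theta})$ does not vanish. Its argument has positive derivative in $(0,\pi)$, and increases by a multiple of $\pi$ which is at least $n\pi$.
\item[$(ii)$] Let $\bW$ be a pair vanishing at $z_0=(x_0,0)$. Assume that $|\wt w'|\leq C|w|$ near $x_0$, and that $w(x)=\gamma(x-x_0)^n+O(|x-x_0|^{n+1})$ with $\gamma\neq0$. Then, as $r\downarrow0$,
\[
r^{-n}W(z_0+rz)+ir^{-n-a}\wt W(z_0+rz)\to\gamma\bH_n(z)
\]
uniformly on bounded subsets of $\overline\HH$, and so do the $x$-derivatives.
\end{itemize}
\end{lemma}

\begin{proof}
On the unit semicircle, \eqref{eq:CR} and homogeneity give $\partial_\theta\wt H_n=n\sigma H_n$ and $\partial_\theta H_n=-(n+a)\wt H_n/\sigma$. This is a linear system with integrable coefficients, so $\bH_n$ does not vanish. Its argument $\vartheta_n$ satisfies $\vartheta_n(0)=0$ and
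\[
\vartheta_n'=n\sigma\cos^2\vartheta_n+(n+a)\sigma^{-1}\sin^2\vartheta_n>0 .
\]
By comparison, $\vartheta_n(\pi)$ is strictly increasing in $n$. It is a positive multiple of $\pi$ because $\wt H_n(-1,0)=0$. This proves $(i)$.

For $(ii)$, note that $\wt w$ vanishes at $x_0$ to order at least $n+1$. Hence the terms of \eqref{eq:expansion} which contain $\wt w$ contribute $O(r^{n+1-a})$ to $W$ and $O(r^{n+1})$ to $\wt W$. The other terms give $\gamma\bH_n$ in the limit. The same argument applies to $\bW_x$.
\end{proof}

The following lemma is the basic tool of the paper.

\begin{lemma}\label{lem:persist}
Let $\bW\not\equiv0$ be a pair with $\bW(z_0)=\bW_x(z_0)=0$ at some $z_0\in\overline\HH$. Let $q_\delta(z)$ be a complex function, continuous in $(\delta,z)$ near $(0,z_0)$, such that $|q_0-\bW_x|\leq C|\bW|$. If $z_0\in\partial\HH$, assume in addition that $\bW$ is as in Lemma \ref{lem:boundary} $(ii)$, and that every $q_\delta$ is real on $\{y=0\}$.

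Then, for all small $\delta$, the function $q_\delta$ vanishes at some point of $\overline\HH$ close to $z_0$.
\end{lemma}

\begin{proof}
Let $n\geq2$ be the order of the zero. If $z_0\in\HH$, then by \eqref{eq:interior} the winding number of $q_0$ on a small circle around $z_0$ is $n-1\neq0$. The same holds for $q_\delta$ if $\delta$ is small.

If $z_0\in\partial\HH$, then $|\bW|=O(r^{n+a})=o(r^{n-1})$ at distance $r$ from $z_0$. Thus, by Lemma \ref{lem:boundary} $(ii)$,
\[
\big(r^{1-n}\operatorname{Re}q_0+ir^{1-n-a}\operatorname{Im}q_0\big)(z_0+re^{i\theta})\to n\gamma\bH_{n-1}(e^{i\theta})
\]
uniformly in $[0,\pi]$. Fix $r$ small. On the semicircle of radius $r$, the function $q_0$ does not vanish and its argument increases by a positive multiple of $\pi$. The same is true of $q_\delta$ for small $\delta$. If $q_\delta$ had no zero in the closed half-disk, its argument would be constant on the diameter, where it is real. Its winding number on the boundary of the half-disk would then be nonzero, a contradiction.
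\end{proof}

\section{Estimates for symmetric periodic waves}\label{sec:waves}

By a {\em wave} we mean a nonconstant, even, $2L$-periodic solution $v$ of \eqref{eq:main} which is nonincreasing in $[0,L]$. We write
\[
k=\pi/L,\qquad v=\sum_{j\in\Z}v_je^{ijkx},\qquad M=v(0),\qquad m=v(L),\qquad c=v_0 .
\]
Integrating the equation shows that $c$ is the mean of both $v$ and $v^2$. Hence $c<1$. Let $\bV$ be the pair of $v$, and set $P:=\wt V_x=-\sigma V_y$. Then $P(\cdot,0)=f(v)$ and $P_y=\sigma V_{xx}$. We have
\begin{equation}\label{eq:signs}
V_x<0\ \text{ in }(0,L)\times[0,+\infty),\qquad V_{xx}(0,y)<0<V_{xx}(L,y)\ \text{ for }y\geq0 .
\end{equation}
For $y>0$ this follows from the maximum principle and Hopf's lemma. For $y=0$, apply Lemma \ref{lem:boundary} to $\bV_x$ minus an imaginary constant. At a zero of $v'$ of order $n$, the function $V_x$ changes sign at least $n$ times on small semicircles. So $v'$ has no zero in $(0,L)$, and its zeros at $0$ and $L$ are simple.

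By \eqref{eq:conj} and \eqref{eq:signs}, $\wt V>0$ for $0<x<L$, and $\wt V=0$ for $x=0,L$. On $\{x=0\}$, $P$ is positive and decreases to $0$, while $V$ decreases from $M$ to $c$. On $\{x=L\}$, $P$ is negative and increases to $0$, while $V$ increases from $m$ to $c$. In particular,
\[
0<m<c<1<M\qquad\text{and}\qquad\bV_x\neq0\ \text{ in }\overline\HH .
\]

The extension of $\cos(kx)$ is $\cos(kx)K(ky)$, where $K(r)$ is a positive multiple of $r^sK_s(r)$ and $K_s$ is the modified Bessel function. Both $K$ and $-K'$ are asymptotic to the same multiple of $r^{s-1/2}e^{-r}$. For $j\ge1$ we have $\pi jv_j=\int_0^L|v'|\sin(jkx)\,dx$, so $v_1>0$ and $|v_j|\leq v_1$. Therefore, as $y\to+\infty$,
\begin{equation}\label{eq:asymp}
V-c+i\wt V/\sigma=2v_1K(ky)\big(e^{ikx}+o(1)\big),\qquad V_x-iV_y=2v_1K(ky)\big(ike^{ikx}+o(1)\big).
\end{equation}
The errors are uniform in $x$, and in the wave as long as $k$ stays in a compact subset of $(0,+\infty)$.

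We first show that the curves $\bV(\cdot,y)$ are starshaped with respect to $c$.

\begin{lemma}\label{lem:star}
For every wave, $S:=(V-c)P-\wt VV_x>0$ in $\overline\HH$.
\end{lemma}

\begin{proof}
The function $S$ is even and $2L$-periodic in $x$. It is positive for $x=0,L$, and also for large $y$ by \eqref{eq:asymp}. For $0<x<L$, set
\[
\eta=(V-c)/|V_x|,\qquad g=\wt V+\eta P=S/|V_x| .
\]
If the lemma fails, $g$ attains a nonpositive minimum at some $z_0\in(0,L)\times[0,+\infty)$. Let $\theta=\eta(z_0)$. The nonconstant pair $\bV-c+\theta\bV_x$ takes a value $i\beta$, with $\beta$ real, exactly where $\eta=\theta$ and $g=\beta$. Since it is an open map in $\HH$, we must have $z_0=(x_0,0)$.

There $\eta f(v)\le-\wt v<0$, which forces $c<v(x_0)<1$. At $z_0$,
\[
0=g_x=\eta_xf(v)+f(v)-(v-c)f'(v)=\eta_xf(v)+f(c)-(v-c)^2 ,
\]
and hence $\eta_x(z_0)<0$. On the other hand, \eqref{eq:CR} gives $g_y=\sigma|V_x|\eta_x+P\eta_y$. Near $z_0$ the function $\eta_y$ is bounded, since $V_y=-P/\sigma$ and $V_{xy}=-P_x/\sigma$ are, while $\sigma\to+\infty$. So $g_y(x_0,y)<0$ for small $y>0$, which contradicts minimality.
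\end{proof}

We say that $v$ has {\em monotone coefficients} if $v_1\geq v_2\geq v_3\geq\cdots$. Then all $v_j$ are nonnegative. Note that $v_0\geq v_1$ always holds, because $v>0$.

\begin{lemma}\label{lem:height}
If a wave has monotone coefficients, then $c^2\leq1-(M-1)^2$ and $m+M\leq2$.
\end{lemma}

\begin{proof}
Set $\ell_j=|jk|^{2s}$, so that the equation reads $(\ell_j+1)v_j=(v^2)_j$. For $n\in\Z$ let $C_n=\sum_{l\in\Z}v_lv_{|l|+n}$, and note that $C_n+C_{-n}=2(v^2)_n$. For $j\geq1$,
\[
\sum_{l\in\Z}v_l\,(v^2)_{|l|+j}=\sum_{n\in\Z}v_{j-n}C_n=\sum_{n\geq1}(v_{j-n}-v_{j+n})C_n+\sum_{n\in\Z}(v^2)_n\,v_{|n|+j}.
\]
Since $2s\geq1$, we have $\ell_{|l|+j}\geq\ell_l+\ell_j$. Using the equation twice,
\[
\sum_{l\in\Z}v_l\,(v^2)_{|l|+j}=\sum_{l\in\Z}(\ell_{|l|+j}+1)v_lv_{|l|+j}\geq\ell_jC_j+\sum_{l\in\Z}(v^2)_l\,v_{|l|+j}.
\]
Consider the symmetric operator on sequences indexed by $j\geq1$,
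\[
(\cT\xi)_j=(\ell_j+1)\xi_j-\sum_{n\geq1}(v_{j-n}-v_{j+n})\xi_n .
\]
The two displays say that $(\cT C)_j\leq C_j$, and the equation says that $(\cT v)_j=C_j$. Hence $e_j:=v_j-C_j$ satisfies $\cT e\geq0$. Since $v_{j-n}\geq v_{j+n}$, the negative part $e^-$ satisfies $\cT e^-\leq0$. All these sequences decay rapidly, and thus
\[
\sum_{j\geq1}C_je_j^-=\sum_{j\geq1}v_j(\cT e^-)_j\leq0 .
\]
As $C_j>0$ whenever $e_j<0$, we conclude that $e_j\geq0$ for all $j\geq1$.

Now let $A=c/2+\sum_{j\geq1}v_je^{ijkx}$. Since $\sum_{j\in\Z}v_j^2=c$,
\[
v-2|A|^2=\frac{c^2}2+2\sum_{j\geq1}e_j\cos(jkx).
\]
At $x=0$ and $x=L$ we have $2A=v$, and the left-hand side equals $\frac12(1-(v-1)^2)$. Therefore $1-(M-1)^2\geq c^2$ and $1-(M-1)^2\geq1-(1-m)^2$.
\end{proof}

We combine this bound with the Hamiltonian of \cite{CabreSire,CSM},
\[
h:=F(v(x))+\frac12\int_0^{\infty}\sigma\,(V_x^2-V_y^2)\,dy .
\]
It does not depend on $x$, since the derivative of the second term is $\int_0^\infty(PV_x)_y\,dy=-f(v)v'$. Define
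\[
\zeta(r):=2(h-F(r))+rf(r)=2h+r^3/3,\qquad b_+:=\frac{\zeta(M)}{f(M)},\qquad b_-:=\frac{\zeta(m)}{f(m)} .
\]
On the lines $x=0$ and $x=L$ we have $2(h-F(v))=\int_0^\infty PV_y\,dy$. Integrating by parts,
\begin{equation}\label{eq:lines}
\zeta(v)=-\int_0^{\infty}VP_y\,dy,\qquad f(v)=-\int_0^{\infty}P_y\,dy\qquad\text{for }x=0,L .
\end{equation}
So $b_+$ and $b_-$ are averages of $V$ on these lines, and $m<b_-<c<b_+$.

\begin{lemma}\label{lem:chi}
For a wave with monotone coefficients, the function
\[
\chi(r):=\begin{cases}\zeta(r)-b_-f(r),&m\leq r\leq1,\\ \zeta(r)-b_+f(r),&1\leq r\leq M,\end{cases}
\]
vanishes at $m$ and $M$, and is positive in $(m,M)$.
\end{lemma}

\begin{proof}
In $(m,1)$ we have $\chi'=(r-b_-)^2+b_-(1-b_-)>0$. Hence $\chi>0$ in $(m,1]$, and in particular $\zeta(1)>0$. It remains to see that $\zeta/f$ is decreasing in $(1,M]$. This holds if
\[
\Xi(r):=\zeta f'-\zeta'f=\tfrac13r^3(2-r)+2h(2r-1)
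\]
is positive there. Now $\Xi$ is concave in $[1,+\infty)$ and $\Xi(1)=\zeta(1)>0$. It thus suffices to show that $\Xi(M)>0$.

On the line $x=L$ we have $|P|\leq m(1-m)$, and so
\[
-2h=-2F(m)+\int_0^{\infty}|P|V_y\,dy\leq-2F(m)+m(1-m)(c-m)=cm(1-m)+\frac{m^3}3 .
\]
Write $M=1+d$. By Lemma \ref{lem:height}, $0<d<1$, $c\leq\bar c:=1-d^2/2$, and $m\leq1-d$. The function $3\bar c\,m(1-m)+m^3$ is increasing in $m\in[0,1]$. Hence
\[
-6h\leq(1-d)\big(1+d+d^2-\tfrac32d^3\big),
\]
and therefore
\[
3\,\Xi(M)=(1-d)(1+d)^3+6h(1+2d)\geq(1-d)\big(\tfrac12d^3+3d^4\big)>0 .\qedhere
\]
\end{proof}

\section{The nested family of periodic waves}\label{sec:family}

Let $X$ be the space of even $2\pi$-periodic functions of class $H^3$. Even periodic solutions $v(x)=\mathsf v(kx)$ correspond to zeros of the smooth map
\[
\mathcal F:X\times(0,+\infty)\to X,\qquad\mathcal F(\mathsf v,k)=\mathsf v-\big(k^{2s}\Ds+1\big)^{-1}\mathsf v^2 .
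\]
Its differential is Fredholm of index one. In the variable $x$, an element of its kernel at a wave $v$ is a function
\[
\phi=\phi_*-\frac\lambda L\,xv',\qquad\text{where}\quad\Ds\phi_*-f'(v)\phi_*=\frac{2s\lambda}Lf(v).
\]
Here $\phi_*$ is even and $2L$-periodic, and $\lambda\in\R$ is the variation of $L$. We call $\phi$ a {\em Jacobi field}. It is real analytic, by the argument that gave \eqref{eq:analytic}. If $\bPhi_*$ is the pair of $\phi_*$, the corresponding variation of $\bV$ is the pair
\[
\bPhi=\bPhi_*-\frac\lambda L\big(x\bV_x+y\bV_y-ia\wt V\big).
\]
Its traces satisfy $\wt\phi'=f'(v)\phi$, and $\wt\Phi\to0$ as $y\to+\infty$, uniformly for $|x|\leq L$. For $\theta\in\R$ we put
\[
\bPhi_\theta:=\bPhi+\theta\bV_x .
\]
The real part of $\bPhi$ is even about $x=0$ and its imaginary part is odd. The pair $\bPhi_\lambda$ has the same symmetry about $x=L$. Consider the two determinants
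\[
J:=\phi'v'-\phi v''\ \text{ in }\R,\qquad N:=\Phi P-\wt\Phi V_x\ \text{ in }\overline\HH .
\]
They do not change if $\bPhi$ is replaced by $\bPhi_\theta$. Hence they are even about both $x=0$ and $x=L$. They measure how fast the curves $(v,v')$ and $(v,\wt v)$ expand.

\begin{proposition}\label{prop:jacobi}
Let $v$ be a wave with monotone coefficients, and let $\phi\not\equiv0$ be a Jacobi field with $J\geq0$. Then $J>0$ and $N(\cdot,0)>0$ in $\R$.
\end{proposition}

\begin{proof}
In $(0,L)$ set $\eta=-\phi/v'$ and $g=\wt\phi+\eta f(v)=N(\cdot,0)/|v'|$. Then
\[
\eta'=-J/(v')^2\leq0,\qquad g'=\eta'f(v).
\]
The function $\eta$ is analytic. It is not constant, since $\phi$ is even and $v'$ is odd. So it is strictly decreasing, and $g$ attains its minimum at the point $x_1$ where $v(x_1)=1$.

\case{Positivity of $N$}
By \eqref{eq:CR}, the form $V\,d\wt\Phi-\Phi\,d\wt V$ is closed. We integrate it on the boundary of the half-strip $(0,L)\times(0,+\infty)$. It equals $v^2\phi\,dx$ on the bottom, $0$ on $\{x=0\}$, and $-\lambda VP_y\,dy$ on $\{x=L\}$, and it decays as $y\to+\infty$. By \eqref{eq:lines},
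\[
\int_0^Lv^2\phi\,dx=-\lambda\zeta(m).
\]
Also, $\wt\phi(0)=0$ and $\wt\phi(L)=-\lambda f(m)$. At $0$ and $L$, the function $\chi(v)$ vanishes to second order and $\eta$ has at most a simple pole. Integrating by parts,
\[
\begin{split}
\int_0^L(-\eta')\,\chi(v)\,dx&=-\int_0^L\chi'(v)\phi\,dx\\
&=\lambda\zeta(m)+b_+\wt\phi(x_1)+b_-\big(\wt\phi(L)-\wt\phi(x_1)\big)=(b_+-b_-)\,g(x_1).
\end{split}
\]
By Lemma \ref{lem:chi}, we get $g\geq g(x_1)>0$ in $(0,L)$.

If $\phi(0)=0$, then $\eta\to0$ and $g\to0$ as $x\to0$. If $\phi(L)=0$, then $\eta\to\lambda$ and $g\to0$ as $x\to L$. Both are impossible. Hence $N(\cdot,0)=\phi f(v)$ is nonzero at the endpoints too. So $N(\cdot,0)>0$ in $[0,L]$ and $\phi(0)>0>\phi(L)$. By \eqref{eq:signs}, $J>0$ at $0$ and $L$.

\case{Positivity of $J$}
Suppose that $\eta'(x_0)=0$ for some $x_0\in(0,L)$, and let $\theta=\eta(x_0)$. The trace $\phi_\theta=(\eta-\theta)|v'|$ is positive in $[0,x_0)$, negative in $(x_0,L]$, and has a zero of order at least $3$ at $x_0$.

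Apply Lemma \ref{lem:boundary} to $\bPhi_\theta-ig(x_0)$. The blow-up limit takes a value in $i(0,+\infty)$ at some point of the unit semicircle, where its real part has a simple zero. By \eqref{eq:CR}, the convergence is $C^1$ on compact subsets of $\HH$. The implicit function theorem then gives an arc entering $\HH$ from $(x_0,0)$ on which $\Phi_\theta=0$ and $\wt\Phi_\theta$ is strictly increasing. By the remarks after \eqref{eq:interior}, it can be continued with these two properties through every point of $\HH$ that it reaches.

While it stays in the half-strip, the arc remains bounded, since $\wt\Phi_\theta\geq g(x_0)>0$ on it. It cannot approach the bottom again, since there $\Phi_\theta$ vanishes only at $x_0$. In a compact subset of $\HH$ the set $\{\Phi_\theta=0\}$ is contained in a finite graph. Therefore the arc reaches one of the two vertical sides. Let $\Sigma$ be its part up to the first such point. It is a simple arc.

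Assume that $\Sigma$ ends at $(0,y_1)$. Let $D$ be the Jordan domain bounded by $[-x_0,x_0]\times\{0\}$, by $\Sigma$, and by the mirror image of $\Sigma$. On $\Sigma$ we have $N=\wt\Phi_\theta|V_x|$. Hence $N>0$ on $\partial D\setminus\{(0,y_1)\}$, and no $\bPhi_\tau$ vanishes on this set. At $(0,y_1)$ we have $\wt\Phi_\tau=\tau P\neq0$ for $\tau>0$. So the degree of $\bPhi_\tau$ in $D$ is the same for all $\tau>0$. For large $\tau$ it is the degree of $\bV_x$, which is zero. Since all zeros have positive index, $\bPhi_\tau$ has no zero in $D$ for $\tau>0$. Letting $\tau\downarrow0$, the same holds for $\bPhi$.

As $\wt\Phi(0,\cdot)=0$, this shows that $\Phi(0,y)>0$ for $0\leq y<y_1$. Thus $\Phi_\theta\geq0$ on the boundary of $D^+=D\cap\{x>0\}$, and by the maximum principle in all of $D^+$. By \eqref{eq:CR}, the derivative of $\wt\Phi_\theta$ along $\Sigma$ is $\sigma\partial_\nu\Phi_\theta\leq0$, where $\nu$ is the outer normal of $D^+$. This is a contradiction.

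If $\Sigma$ ends on $\{x=L\}$, we reflect across this line and use $\bPhi_\lambda$ in place of $\bPhi$. We obtain $\Phi_\theta\leq0$ in the part of the half-strip enclosed by $\Sigma$. This region lies to the right of $\Sigma$, so again $\wt\Phi_\theta$ cannot increase along $\Sigma$.
\end{proof}

To continue the waves, we also need the monotonicity of the coefficients to be an open condition. Given an even periodic solution, let $p_0=v_1$ and $p_j=v_j$ for $j\neq0$, and set
\[
\delta_j=p_j-p_{j+1},\qquad B=\sum_{j\geq0}(2j+1)|\delta_j|,\qquad\Lambda_j=|jk|^{2s}+1-2v_0+2v_1 .
\]

\begin{lemma}\label{lem:coef}
\begin{itemize}
\item[$(i)$] Assume that, for some $n\geq2$, we have $\Lambda_n>2B$, and $v_j\geq0$ and $\delta_j\geq0$ for $1\leq j<n$. Then $v$ has monotone coefficients.
\item[$(ii)$] If a wave has monotone coefficients, then $v_j>0$ and $\delta_j>0$ for all $j\geq1$.
\end{itemize}
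\end{lemma}

\begin{proof}
For $j\geq1$ the equation reads $\Lambda_jp_j=(p*p)_j$. Since $p=\sum_{l\geq0}\delta_l\mathbf 1_{[-l,l]}$, we have $\sum_{j\in\Z}|p_j|\leq B$ and
\begin{equation}\label{eq:delta}
\Lambda_j\delta_j=(\Lambda_{j+1}-\Lambda_j)\,p_{j+1}+\sum_{l,l'\ge0,\ |l-l'|\leq j\leq l+l'}\delta_l\delta_{l'} .
\end{equation}
In case $(i)$, for $j\geq n$ we get $\Lambda_jp_j\geq-2B\sup p^-$, and hence $p^-=0$. In the last sum of \eqref{eq:delta} there are at most $2l+1$ values of $l'$ for each $l$, and conversely. So $\Lambda_j\delta_j\geq-2B\sup\delta^-$ for $j\geq n$, and hence $\delta^-=0$.

In case $(ii)$, $v_1>0$ and $\Lambda_{j+1}v_{j+1}\geq v_1v_j$ give $v_j>0$ for all $j\ge1$. Then $\Lambda_jv_j=(p*p)_j>0$, and \eqref{eq:delta} gives $\delta_j>0$.
\end{proof}

\begin{proposition}\label{prop:family}
There are $M_*\in(1,2]$ and a smooth curve of waves $v_M$, $1<M<M_*$, with $v_M(0)=M$, such that:
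\begin{itemize}
\item[$(i)$] The Jacobi field $\partial_Mv_M$ satisfies $J>0$ and $N(\cdot,0)>0$.
\item[$(ii)$] The curve $(\mathsf v_M,k_M)\in X\times(0,+\infty)$ extends smoothly to $M=1$, with $k_1=1$. If $\alpha_M$ is the coefficient of $\cos x$ in $\mathsf v_M$, then $\mathsf v_M=1+\alpha_M\cos x+O(\alpha_M^2)$ as $M\downarrow1$.
\item[$(iii)$] The integrals $\int_0^{L_M}v_M$ are bounded, and $L_M\to+\infty$ as $M\uparrow M_*$. In particular, the mean $c_M$ tends to $0$.
\end{itemize}
\end{proposition}

\begin{proof}
Call a wave {\em admissible} if it has monotone coefficients and a nonzero Jacobi field with $J\geq0$.

Let $v$ be admissible. By Proposition \ref{prop:jacobi}, the conditions $J\geq0$ and $J>0$ define the same subset of the unit sphere of Jacobi fields. This subset is nonempty, open, and closed, and it does not contain two opposite points. Hence the kernel of $D\mathcal F$ has dimension one, and $D\mathcal F$ is onto. The zeros of $\mathcal F$ near $v$ thus form a smooth curve. It is parametrized by $M$, since $\phi(0)\neq0$. Close to $v$, its elements are waves by \eqref{eq:signs}, they have monotone coefficients by Lemma \ref{lem:coef} with $n$ large, and their tangent field satisfies $J>0$. So they are admissible.

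The kernel of $\Ds-1$ in $X$ is spanned by $\cos x$. The corresponding eigenvalue $k^{2s}-1$ of $k^{2s}\Ds-1$ crosses zero transversally at $k=1$. The theorem of Crandall and Rabinowitz \cite{CR} gives a smooth curve of zeros of $\mathcal F$ with $\mathsf v=1+\alpha\cos x+O(\alpha^2)$ and $k=1+O(\alpha)$, where $\alpha=2v_1$. For small $\alpha>0$ these are waves. They have monotone coefficients by Lemma \ref{lem:coef} $(i)$ with $n=2$, because $B\to0$ and $\Lambda_2\to2^{2s}-1$. The field $\partial_\alpha v$ has $J=\alpha+O(\alpha^2)$. Hence they are admissible. Let $(1,M_*)$ be the maximal interval to which this curve of admissible waves extends. By Lemma \ref{lem:height}, $M_*\leq2$. This proves $(i)$ and $(ii)$.

Testing the equation for $v'$ with $\sin(kx)$ gives $k^{2s}\leq\max f'(v)\leq3$. Suppose that $L_M$ stays bounded along a sequence $M\uparrow M_*$. By \eqref{eq:analytic}, a subsequence of the waves converges in $X\times(0,+\infty)$. The normalized Jacobi fields also have a convergent subsequence, by their equation. The limit is an admissible wave of height $M_*$. The curve can then be continued past $M_*$, a contradiction.

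Finally, let $R\in(0,L]$ be the largest number such that $v\geq3/4$ in $[0,R]$. For $\xi\in C_c^1((0,L)\times[0,+\infty))$, we test the equation of $V_x$ with $\xi^2/V_x$ to get
\[
\int_0^Lf'(v)\,\xi(x,0)^2\,dx\leq\int_\HH\sigma|\nabla\xi|^2 .
\]
Take $\xi=\xi_0(\cdot/R)$, with a fixed $\xi_0$ supported in $(0,1)\times[0,1)$ and of nonzero trace. Then $R\leq CR^a$, so $R\leq C$. Since $f(v)$ has mean zero, $\frac14\int_R^Lv\leq-\int_R^Lf(v)=\int_0^Rf(v)\leq2R$. This proves $(iii)$.
\end{proof}

From now on $v_M$ for $M=1$ is the constant $1$, and $\bV_M$ is the pair of $v_M$. The {\em orbit} of a solution $u$ is the set $\{(u(x),u'(x)):x\in\R\}$.

\section{A barrier in the phase plane}\label{sec:barrier}

In this section and the next, we fix a solution with infimum $\mu>0$. From $u=G*u^2$ we see that $\mu\leq1$. Let $\UU$ be the closure of the set of its translates under locally uniform convergence. By \eqref{eq:analytic}, $\UU$ is a compact, translation invariant set of solutions $u\geq\mu$. By dominated convergence, $\bU$ and $\bU_x$ depend continuously on $(u,z)\in\UU\times\overline\HH$, and they are uniformly bounded. Using Proposition \ref{prop:family} $(iii)$, we fix $M_1\in(1,M_*)$ and $b$ such that
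\[
c_{M_1}<b<\min\{\mu,1/2\}.
\]

\begin{proposition}\label{prop:barrier}
No element of $\UU$ has an orbit which meets the orbit of $v_{M_1}$.
\end{proposition}

\begin{proof}
We sweep with the Galilean transforms of $v=v_{M_1}$. Let $t(y)=\int_0^y1/\sigma$. This is a multiple of $y^{2s}$, and $-t(y)+ix$ is a pair. For $\omega>0$, let $\bPsi_\omega$ be a pair with real part
\[
\Psi_\omega(z)=\omega V(z')-\frac{\omega-1}2-\frac{\omega^2-1}4\,t(y),\qquad z'=(x',y'):=\omega^{1/(2s)}z .
\]
Then $\partial_x\wt\Psi_\omega(z)=\omega^2P(z')+(\omega^2-1)/4$, and a direct computation gives $\wt\psi_\omega'=f(\psi_\omega)$. For $u\in\UU$, define
\[
\Gamma_u=\frac{\bU_x}{U-b}\ \text{ in }\overline\HH,\qquad\Gamma_\omega=\frac{\partial_x\bPsi_\omega}{\Psi_\omega-b}\ \text{ in }\{\Psi_\omega>b\}.
\]
Let $\cO$ be the set of $\omega\geq1$ such that $\Gamma_u(z)=\Gamma_\omega(z)$ for some $u\in\UU$ and some $z$. By translation invariance, an equality $\Gamma_u(x,y)=\Gamma_\omega(\bar x,y)$ with $\omega\ge1$ also implies $\omega\in\cO$. If the proposition fails, then $1\in\cO$. We show that $\cO$ is empty.

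For $\omega\geq1$ set $\gamma_\omega=\frac12-(\frac12-b)/\omega\geq b$ and $\kappa_\omega=(1-\omega^{-2})/4\in[0,\frac14]$. Then
\[
\Gamma_\omega(z)=\frac{\omega^{1/(2s)}V_x(z')+i\omega\,(P(z')+\kappa_\omega)}{V(z')-\gamma_\omega-\kappa_\omega t(y')} ,
\]
and the denominator is $(\Psi_\omega-b)/\omega$. Thus $z'\in\{V\geq b\}$. Since $b>c_{M_1}$, this set is compact modulo periods and does not meet the line $x=L$. On it, $|V_x+i(P+\kappa_\omega)|$ is therefore bounded below by a positive constant independent of $\omega$. The functions $\Gamma_u$ are uniformly bounded. It follows that, whenever $\Gamma_u(z)=\Gamma_\omega(z)$, both $\omega$ and $y$ are bounded and the denominator is bounded away from zero. So $\cO$ is compact.

Suppose that $\cO\ne\emptyset$. Let $\omega_0=\max\cO$, with $\Gamma_u(z_0)=\Gamma_{\omega_0}(z_0)$, and write $\bPsi=\bPsi_{\omega_0}$.

\case{Case $z_0\in\HH$}
Let $\rho=(U-b)/(\Psi-b)$ at $z_0$. Let $\bW$ be the pair with real part $U-b-\rho(\Psi-b)$ which vanishes at $z_0$. Then $\bW_x(z_0)=0$. Also $\bW\not\equiv0$, because $\Psi<b$ somewhere. The functions $q_\delta=(U-b)(\Gamma_u-\Gamma_{\omega_0+\delta})$ satisfy $q_0=\bW_x-W\Gamma_{\omega_0}$. By Lemma \ref{lem:persist}, $\omega_0+\delta\in\cO$ for small $\delta>0$, a contradiction.

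\medskip
Now let $z_0=(x_0,0)$. Since $f(b)<0$, the function $f(r)/(r-b)=r+b-1+f(b)/(r-b)$ has positive derivative for $r>b$. Comparing first imaginary parts and then real parts, we find $u=\psi$ and $u'=\psi'$ at $x_0$. Let $\bW$ be the pair with real part $U-\Psi$ which vanishes at $z_0$. Its trace $w=u-\psi$ is analytic, and is not identically zero since $\min\psi<b$. Moreover $\wt w'=f(u)-f(\psi)$. So Lemma \ref{lem:boundary} $(ii)$ applies, with some $n\geq2$ and $\gamma\neq0$.

\case{Case $z_0\in\partial\HH$ and $\psi'(x_0)\neq0$}
For $(\delta,z)$ near $(0,z_0)$, solve $\Psi_{\omega_0+\delta}(\bar x,y)=U(x,y)$ for $\bar x$ near $x_0$, and set
\[
q_\delta(z)=\bU_x(x,y)-\partial_x\bPsi_{\omega_0+\delta}(\bar x,y).
\]
This function is real on $\{y=0\}$. For $\delta=0$ we have $|\bar x-x|\leq C|W|$, and so $|q_0-\bW_x|\leq C|W|$. Again Lemma \ref{lem:persist} contradicts the maximality of $\omega_0$.

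\case{Case $z_0\in\partial\HH$ and $\psi'(x_0)=0$}
As $\psi(x_0)>b$, the point $x_0$ is a maximum of $\psi$, and we may assume $x_0=0$. Consider the map $(\omega,\bar x)\mapsto\Gamma_\omega(\bar x,y)$. At $(\omega_0,0)$ and $y=0$, its $\bar x$-derivative is real and nonzero, since $\psi''(0)<0$. Its $\omega$-derivative is a positive multiple of $i$, since $\psi_\omega(0)=\frac12+\omega(M_1-\frac12)$. By the inverse function theorem, with $y$ as a parameter, for $z$ near $0$ we can solve
\[
\Gamma_{\omega(z)}(\bar x(z),y)=\Gamma_u(z),
\]
and $\omega(z)\leq\omega_0$ by maximality. We have $\Gamma_u-\Gamma_{\omega_0}=(\bW_x-W\Gamma_{\omega_0})/(U-b)$. Here $W$ and $W_x$ are $O(|z|^{n-1})$, while $\wt W_x=n\gamma\wt H_{n-1}+o(|z|^{n-1+a})$. Since $a<0$, for some $\kappa>0$,
\[
\omega(z)-\omega_0=\kappa\gamma\wt H_{n-1}(z)+o(|z|^{n-1+a}).
\]
If $n\geq3$, then $\wt H_{n-1}$ takes both signs by Lemma \ref{lem:boundary} $(i)$. Hence $n=2$ and $\gamma<0$, that is, $u''(0)<\psi''(0)<0$.

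Take now $z=(x,0)$ with $x\ne0$ small. As before, $u(x)=\psi_{\omega(z)}(\bar x)$ and $u'(x)=\psi_{\omega(z)}'(\bar x)$. By Taylor's formula,
\[
\psi_{\omega(z)}(0)-u(x)=\frac{u'(x)^2}{2|\psi''(0)|}(1+o(1)),\qquad
\psi_{\omega_0}(0)-u(x)=\frac{u'(x)^2}{2|u''(0)|}(1+o(1)),
\]
where we used $\psi_{\omega_0}(0)=u(0)$. The first quantity is larger. Thus $\omega(z)>\omega_0$, a contradiction.
\end{proof}

\section{A maximum principle for contacts}\label{sec:contact}

We say that $u\in\UU$ has a {\em contact} with a pair $\bPsi$ at $z\in\overline\HH$ if
\[
U(z)=\Psi(z)\qquad\text{and}\qquad\bU_x(z)=\bPsi_x(z).
\]
The {\em gap} of the contact is $\beta=\wt U(z)-\wt\Psi(z)$. A {\em wave contact} is a contact with a horizontal translate of some $\bV_M$, $1\leq M\leq M_1$. On the boundary, a wave contact just means that $u$ and the translate of $v_M$ have the same value and the same derivative at that point.

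\begin{lemma}\label{lem:wavecontact}
Assume that $u\in\UU$ has a wave contact with gap $\beta$ at a boundary point. Then either $u$ equals the corresponding translate of $v_M$, and so $\beta=0$, or $u$ has wave contacts with every gap close to $\beta$.
\end{lemma}

\begin{proof}
After a translation, the contact is with $\bV_{M_0}$ at $z_0=(x_0,0)$. By Proposition \ref{prop:barrier}, $M_0<M_1$. We claim that there is a continuous function $\cA(y,\xi)$, defined for small $y\geq0$ and complex $\xi$ near $\bV_{M_0}(z_0)$, with the following two properties. First, for each $(y,\xi)$ there are $M\in[1,M_1)$ and $\bar x$ such that
\[
\bV_M(\bar x,y)=\xi,\qquad\partial_x\bV_M(\bar x,y)=\cA(y,\xi).
\]
Second, $|\cA(y,\xi)-\partial_x\bV_{M_0}(z)|\leq C|\xi-\bV_{M_0}(z)|$ for $z=(x,y)$ near $z_0$.

If $M_0>1$, this follows from the inverse function theorem with $y$ as a parameter. Indeed, the Jacobian of $(M,\bar x)\mapsto\bV_M(\bar x,0)$ is $N(\bar x,0)>0$. If $M_0=1$, we use $\alpha=\alpha_M$ and $\vartheta=k_M\bar x$ as polar coordinates. By Proposition \ref{prop:family} $(ii)$, $\bV_M(\bar x,y)=1+\alpha E(\alpha,\vartheta,y)$, where $E$, $E_\alpha$, and $E_\vartheta$ are continuous and $E(0,\vartheta,0)=e^{i\vartheta}$. For small $\alpha$ and $y$, the map $\alpha e^{i\vartheta}\mapsto\alpha E$ is a small Lipschitz perturbation of the identity. It is thus invertible near $0$, and $|\cA|\leq C\alpha\leq C|\xi-1|$. This proves the claim.

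Assume that $u\not\equiv v_{M_0}$, and let $\bW=\bU-\bV_{M_0}-i\beta$. Its trace $w$ is analytic and $\wt w'=f(u)-f(v_{M_0})$, so $\bW$ is as in Lemma \ref{lem:boundary} $(ii)$. Set
\begin{equation}\label{eq:q}
q_\delta(z)=\bU_x(z)-\cA\big(y,\bU(z)-i(\beta+\delta)\big).
\end{equation}
Then $|q_0-\bW_x|\leq C|\bW|$. Moreover, $q_\delta$ is real on $\{y=0\}$, since $\operatorname{Im}\cA(0,\xi)=f(\operatorname{Re}\xi)$. By Lemma \ref{lem:persist}, $q_\delta$ has a zero for every small $\delta$. This zero is a wave contact with gap $\beta+\delta$.
\end{proof}

The same argument cannot be used at all interior points, since $N$ may vanish in $\HH$. There we use the starshapedness of the waves instead.

\begin{proposition}\label{prop:gap}
Every wave contact has gap zero.
\end{proposition}

\begin{proof}
Suppose that some wave contact has a gap of absolute value $\beta_0>0$.

\case{The enlarged family}
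Let $\bZ_M=(\bV_M-c_M)/\alpha_M$ for $1<M\leq M_1$, and let $\bZ_1$ be the pair of $\cos x$. By Proposition \ref{prop:family} $(ii)$, $\bZ_M$ and $\partial_x\bZ_M$ depend continuously on $M\in[1,M_1]$. Given $\epsilon>0$, set $b_M=c_M-\epsilon\alpha_M$ and consider the pairs
\begin{equation}\label{eq:family}
\bPsi(x,y)=b_M+A\big(\bZ_M(x+\tau,y)+\epsilon\big),\qquad1\leq M\leq M_1,\quad A\geq0,\quad\tau\in\R .
\end{equation}
For $A=\alpha_M$ these are the translates of $\bV_M$.

By \eqref{eq:asymp}, $|\wt\Psi|\leq C\sigma|\nabla\Psi|$ for large $y$, uniformly in $M$, $A$, $\tau$, and $\epsilon$. At a contact, $|\nabla\Psi|=|\nabla U|\leq C/y$. Together with \eqref{eq:conj}, this gives a number $Y$, independent of $\epsilon$, such that all contacts with $y>Y$ have $|\beta|<\beta_0$. We now fix $\epsilon$ so small that $b_M>0$ and
\begin{equation}\label{eq:star}
(Z_M+\epsilon)\,\partial_x\wt Z_M-\wt Z_M\,\partial_xZ_M>0\qquad\text{for }0\leq y\leq Y+1,\ 1\leq M\leq M_1 .
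\end{equation}
This is possible by compactness. Indeed, for $\epsilon=0$ the inequality is Lemma \ref{lem:star} if $M>1$, and its left-hand side is $-\sigma KK'>0$ if $M=1$.

Consider the contacts between elements of $\UU$ and pairs \eqref{eq:family} with $|\beta|\geq\beta_0$. After a translation they occur at $x=0$, with $y\leq Y$ and $|\tau|\le L_M$. The factor $A$ is bounded, since $\partial_x\bZ_M$ does not vanish. Hence there is a contact, of some $u$ with some $\bPsi$ at some $z_0$, for which $|\beta|$ is maximal.

\case{Case $z_0\in\HH$}
Keep $M$ fixed. For $y\leq Y+1$, the argument of the closed curve $\bar x\mapsto\bZ_M(\bar x,y)+\epsilon$ has positive derivative, by \eqref{eq:star}. The curve winds once around the origin, because $\wt Z_M$ has two zeros per period. Thus
\[
\cA\big(y,\,b_M+A(\bZ_M(\bar x,y)+\epsilon)\big):=A\,\partial_x\bZ_M(\bar x,y),\qquad A\ge0,\quad\bar x\in\R,
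\]
defines a continuous function $\cA(y,\xi)$ of $y$ and of all complex $\xi$. It is Lipschitz in $\xi$, being $C^1$ for $\xi\neq b_M$ and positively homogeneous of degree one in $\xi-b_M$.

Let $\bW=\bU-\bPsi-i\beta$. It is not identically zero, since $\wt W\to-\beta$ as $y\to+\infty$. Define $q_\delta$ by \eqref{eq:q} with the present $\cA$. Since $\bPsi_x=\cA(y,\bPsi)$, we have $|q_0-\bW_x|\leq C|\bW|$. Lemma \ref{lem:persist} gives contacts with pairs \eqref{eq:family} of gap $\beta+\delta$, for all small $\delta$. This contradicts the maximality of $|\beta|$.

\case{Case $z_0\in\partial\HH$}
At $z_0$ we have $\wt\psi'=\wt u'=f(u)=f(\psi)$. For $M>1$, the trace $\wt\psi'$ is a translate of $(A/\alpha_M)f(v_M)$. Expanding $f$ around $b_M$,
\[
f(\psi)-\wt\psi'=(A-\alpha_M)\Big(\frac{b_M(1-b_M)}{\alpha_M}+A\,\big(Z_M(x+\tau,0)+\epsilon\big)^2\Big).
\]
The quotient is positive. Since $1-c_M=O(\alpha_M^2)$, the identity extends by continuity to $M=1$, with the quotient replaced by $\epsilon$. In all cases we get $A=\alpha_M$. So the contact is a wave contact, and Lemma \ref{lem:wavecontact} contradicts the maximality of $|\beta|>0$.
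\end{proof}

\begin{corollary}\label{cor:positive}
Every solution with positive infimum is a translate of $v_M$ for some $M\in[1,M_*)$.
\end{corollary}

\begin{proof}
Let $u$ be the solution, and let $\mu$, $\UU$, and $M_1$ be as above. The orbits of $v_M$, $1\leq M\leq M_1$, deform a point continuously into the orbit of $v_{M_1}$, which is a Jordan curve. So they cover the open region enclosed by this curve. The point $(\mu,0)$ lies in that region, since $\min v_{M_1}<\mu\leq1$. It also lies in the closure of the orbit of $u$, since $u''$ is bounded. Hence $u$ has a wave contact at a boundary point. Proposition \ref{prop:gap} excludes the second alternative of Lemma \ref{lem:wavecontact}.
\end{proof}

\section{Proofs of Theorem \ref{thm:main} and Corollary \ref{cor:quadratic}}\label{sec:proofs}

Fix $\xi\in C_c^\infty(-1,1)$ with $0\leq\xi\leq1$ and $\xi=1$ in $[-\frac12,\frac12]$. For $d\geq1$, set $\xi_d=\xi(\cdot/d)$ and $\rho_d(x)=(d+|x|)^{-1-2s}$. Then
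\begin{equation}\label{eq:cutoff}
|\Ds\xi_d|\leq Cd\,\rho_d,\qquad\int_\R\rho_d\leq Cd^{-2s},\qquad G*\rho_d\leq C\rho_d .
\end{equation}

\begin{proposition}\label{prop:zero}
Every solution $u\not\equiv0$ with $\inf u=0$ is a translate of $Q$.
\end{proposition}

\begin{proof}
For any solution $u$, define
\[
I(x)=\iint_{x_1<x<x_2}u^2(x_1)\,u^2(x_2)\,|G'(x_2-x_1)|\,dx_1dx_2 .
\]
Then $I'=u^2\,(G'*u^2)=u^2u'$, so $H[u]:=u^3/3-I$ is a constant. It is preserved under locally uniform limits of translates. Let $\mu=\inf u\leq1$. From $u^2(x_1)u^2(x_2)\geq\mu^2u^2(x_1)+\mu^2u^2(x_2)-\mu^4$ we get $I\geq\mu^2u-\mu^4/2$. Letting $u(x)\to\mu$, we see that $H[u]\leq-\mu^3/6$. Thus $H[u]<0$ if $\mu>0$. If instead $\mu=0$, a sequence of translates converges to a solution which vanishes at a point, hence to $0$. So $H[u]=0$.

Let $u$ be as in the statement. We claim that $E=\{u\geq1/2\}$ is bounded. Note that $u\geq1/4$ in an interval of fixed length around each point of $E$. Suppose that $E$ is unbounded. If the bounded components of $\R\setminus E$ had bounded length, then $u=G*u^2$ would be bounded away from zero on a half-line. Some limit of translates would then have positive infimum and $H=0$, which is impossible.

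Hence there are arbitrarily large $d$ such that, after a translation, $u<1/2$ in $(-d,d)$ and $u(\pm d)=1/2$. Let $\varepsilon=u(x_0)>0$ be the minimum of $u$ in $[-d/2,d/2]$. By the equation and \eqref{eq:cutoff},
\[
\frac{\varepsilon d}2\leq\int(u-u^2)\xi_d=-\int u\,\Ds\xi_d\leq Cd\int u\,\rho_d\leq Cd\int u^2\rho_d .
\]
In particular, $\varepsilon\to0$ as $d\to+\infty$. Next, restrict the integral defining $I(x_0)$ first to $x_1$ near $-d$, and then to $x_2$ near $d$. This gives
\[
\int u^2(x)\,(d+|x|)^{-2-2s}\,dx\leq CI(x_0)=C\varepsilon^3/3 .
\]
Splitting $\int u^2\rho_d$ according to whether $d+|x|\leq1/\varepsilon$ or not, we obtain $\varepsilon\leq C(\varepsilon^2+\varepsilon^{2s})$. This is false for large $d$, since $2s>1$. The claim follows.

Now \eqref{eq:cutoff} gives $\frac12\int_{\R\setminus E}u\,\xi_d\leq C+Cd^{1-2s}$ for all $d\geq1$. So $u\in L^1(\R)$, and $u=G*u^2\in H^s(\R)$. By the results of \cite{FLS,FW} recalled in the Introduction, $u$ is a translate of $Q$.
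\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \eqref{eq:analytic} and Proposition \ref{prop:family} $(iii)$, every sequence $M\uparrow M_*$ has a subsequence along which $v_M$ converges in $C^1_{\rm loc}(\R)$. The limit is an even integrable solution with value $M_*$ at the origin. By Proposition \ref{prop:zero} it is $Q$. Hence $M_*=Q(0)$, and $(a)$ follows. Part $(b)$ follows from Corollary \ref{cor:positive} and Proposition \ref{prop:zero}.

For $(c)$, let $\phi=\partial_Mv_M$. The minimum of $v_M$ is strictly decreasing in $M$, since its derivative is $\phi(L_M)<0$. Given a level $r$ strictly between the minimum and the maximum, let $x_M\in(0,L_M)$ be the point where $v_M=r$. Then
\[
\frac{d}{dM}\,\frac{v_M'(x_M)^2}2=J(x_M)>0 .
\]
So the orbits of the waves $v_M$ are strictly nested. Letting $M\uparrow M_*$, they all lie strictly inside the orbit of $Q$. Therefore the orbits of $0$, $1$, $Q$, and the waves $v_M$ are pairwise disjoint. The orbit of $Q$ is traversed once, and that of $v_M$ once per period. Together with $(b)$, this proves $(c)$.
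\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:quadratic}]
Let now $f$ be any polynomial of degree two. If $f$ does not change sign, then $\int|f(u)|\xi_d\leq Cd^{1-2s}\to0$ by \eqref{eq:cutoff}, and so $u$ is constant. Otherwise $f(r)=\kappa(r-r_0)(r-r_1)$, where we label the roots so that $\kappa(r_1-r_0)>0$. After a dilation in $x$, the function $(u-r_0)/(r_1-r_0)$ solves \eqref{eq:main}, and Theorem \ref{thm:main} applies.
\end{proof}

\end{document}
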